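\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}

\title[Spectrally determined drums with holes]{Annuli and generic discs with small equal holes are spectrally determined}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a plane domain bounded by two nested circles, concentric or not, is determined among all bounded smooth plane domains by its Dirichlet spectrum, and also by its Neumann spectrum. More generally, the spectrum recognizes a disc with any number of round holes of equal size. For almost every choice of the centers, and all but countably many small radii, it also determines the positions of the holes. Smallness is not needed if the holes see each other and the rim, and surround the center. This gives spectrally determined drums of every finite connectivity. The proofs combine heat invariants with an inequality for the elastic energy, and the wave trace with a first variation formula for derivations of the real field.
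\end{abstract}

\maketitle

\section{Introduction}

We prove that one can hear the shape of an annulus, and we obtain spectrally determined plane domains with any prescribed number of holes. The competing domain is only assumed to be bounded and smooth. We are not aware of an earlier example of a multiply connected plane domain that is determined by its Laplace spectrum in this class.

Kac~\cite{Kac} asked whether the eigenvalues of the Laplacian determine a plane domain. The answer is negative for polygons~\cite{GWW}, and the question is open for smooth domains. Few domains are known to be determined among all smooth ones: discs~\cite{Kac}, certain nearly circular ovals found by Watanabe~\cite{Wat}, and ellipses of small eccentricity, by a theorem of Hezari and Zelditch~\cite{HZ}. These are all convex. Other positive results restrict the competitors by analyticity, symmetry or closeness; see~\cite{Zel,DKW,Kov}.

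The number of holes of a connected smooth domain is a classical spectral invariant~\cite{MS}. The heat expansion of a concentric annulus was studied in~\cite{Got}. Among annuli with given radii, the first Dirichlet eigenvalue is monotone in the distance between the centers~\cite{HKK}. These facts do not tell whether a domain that sounds like an annulus is bounded by circles. For the Steklov spectrum, Jin and Wang~\cite{JW} recently showed that concentric annuli are determined among smooth plane domains.

Holes cause three difficulties for the Laplace spectrum. First, the heat invariants are sums over all boundary curves, and the isoperimetric inequality points the wrong way for a hole, whose area is subtracted. Second, the heat invariants do not change when a hole is moved. Third, the wave trace does depend on the positions, but it only provides unlabelled lengths. The unknown billiard table may have tangent or degenerate periodic rays, and their contributions may cancel.

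We overcome the first difficulty with an inequality of Bucur and Henrot~\cite{BH} and Ferone, Kawohl and Nitsch~\cite{FKN}. It bounds the area of a hole from \emph{below} in terms of $\int\kappa^2\,ds$. For the other two we differentiate lengths with a derivation of the field $\R$ that imitates a parallel displacement of the boundary. The derivative of the length of a closed ray is at least $4$, with equality exactly for rays with two reflections. We need the trace formula only at those rays.

The three geometric heat invariants that we use are those of~\cite{Wat}. Heat invariants were used to recognize balls and unions of equal balls from their resonances in odd dimensions in~\cite{HaZw,Chr}. The recovery of generic point sets from unlabelled lengths is studied in~\cite{BK,GGTZ}, and Appendix~\ref{app} is a variant of the argument in~\cite{BK}. The positivity argument in the proof of Theorem~\ref{thm:large} is an equilibrium stress argument from the theory of tensegrity frameworks~\cite{Con}.

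By a \emph{drum} we mean a bounded open subset of $\R^2$ with $C^\infty$ boundary, not necessarily connected. We fix either the Dirichlet or the Neumann condition throughout. Two drums are \emph{isospectral} if their Laplacians have the same eigenvalues with multiplicities. A drum is \emph{spectrally determined} if every drum isospectral to it is congruent to it. A \emph{perforated disc} is a drum
\[
\Omega(R,r,x)=B(0,R)\setminus\bigcup_{j=1}^N\bar B(x_j,r),
\qquad x=(x_1,\dots,x_N),\quad N\geq1,
\]
where $r>0$, $\abs{x_j}<R-r$, and $\abs{x_i-x_j}>2r$ for $i\neq j$. It is an \emph{annulus} if $N=1$.

We write $\Gamma_0$ for the outer circle, called the \emph{rim}, and $\Gamma_j$ for the boundary of the $j$th hole. Put $x_0=0$ and $d_{ij}=\abs{x_i-x_j}$ for $0\leq i<j\leq N$. The distance between $\Gamma_i$ and $\Gamma_j$ is the \emph{gap}
\begin{equation}\label{eq:gap}
g_{0j}=R-r-d_{0j},\qquad g_{ij}=d_{ij}-2r\quad(i\geq1).
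\end{equation}
We always rotate a perforated disc so that $x_1$ lies on the first coordinate axis. The \emph{coordinates of $x$} are the $2N-1$ numbers that remain.

\subsection{Independence and other conditions}

Let $\K=\Q(\pi)$. To locate several holes we use the following conditions.
\begin{enumerate}
\item[(A1)] \emph{Independence.} The numbers $R$, $r$ and the coordinates of $x$ are algebraically independent over $\K$.
\item[(A2)] \emph{Visibility.} For all $0\leq i<j\leq N$, a shortest segment from $\Gamma_i$ to $\Gamma_j$ lies in $\bar\Omega$.
\item[(A3)] \emph{Balance.} The origin is an interior point of the convex hull of $x_1,\dots,x_N$.
\end{enumerate}
The hypotheses of the four theorems are as follows.

\begin{center}
\begin{tabular}{l|c|c|c|c}
 & (A1) & (A2) & (A3) & $r$ small\\ \hline
Circles and radii (Theorem~\ref{thm:circles}) & & & & \\
Annuli (Theorem~\ref{thm:annulus}) & & & & \\
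Balanced holes (Theorem~\ref{thm:large}) & X & X & X & \\
Small holes (Theorem~\ref{thm:small}) & X & & & X
\end{tabular}
\end{center}

\emph{How restrictive the conditions are.}
Condition (A1) fails only on countably many algebraic hypersurfaces, so it holds almost everywhere. Condition (A2) holds for small $r$ if no three of $x_0,\dots,x_N$ are collinear. Conditions (A2) and (A3) hold together on a nonempty open set for every $N\geq3$. They also allow large holes: they hold for all admissible radii when the centers form an equilateral triangle or a square centered at the origin.

\subsection{Main results}

The first theorem says that the class of perforated discs can be heard.

\begin{theorem}[Circles and radii]\label{thm:circles}
Every drum isospectral to a perforated disc $\Omega(R,r,x)$ is congruent to a perforated disc $\Omega(R,r,x')$ with the same radii and the same number of holes.
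\end{theorem}

The other theorems recover the positions. With one hole there are no exceptions.

\begin{theorem}[Annuli]\label{thm:annulus}
Every annulus, concentric or not, is spectrally determined.
\end{theorem}

\begin{theorem}[Balanced holes]\label{thm:large}
Every perforated disc that satisfies \textup{(A1)}, \textup{(A2)} and \textup{(A3)} is spectrally determined.
\end{theorem}

\begin{theorem}[Small holes]\label{thm:small}
Let $x_1,\dots,x_N\in B(0,R)$, and suppose that $R$ and the coordinates of $x$ are algebraically independent over $\K$. There is $r_0>0$ such that $\Omega(R,r,x)$ is spectrally determined for every $r\in(0,r_0)$ for which \textup{(A1)} holds. This excludes only countably many $r\in(0,r_0)$.
\end{theorem}

Theorem~\ref{thm:small} applies for every $N$, which gives the following.

\begin{corollary}
For every $N\geq1$ there is a connected, spectrally determined drum with exactly $N$ holes.
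\end{corollary}

\begin{remark}
The proof of Theorem~\ref{thm:circles} uses that the holes have a common radius, and we make no claim for unequal radii. For $N\geq2$ we do not decide whether every perforated disc is spectrally determined. Theorem~\ref{thm:circles} reduces that question to a finite-dimensional one.
\end{remark}

Section~\ref{sec:rays} contains the geometry of rays. Section~\ref{sec:heat} proves Theorem~\ref{thm:circles} from the heat trace, and Section~\ref{sec:wave} proves the other theorems from the wave trace.

\section{Rays and derivations}\label{sec:rays}

In this section $\Omega=\Omega(R,r,x)$ is a perforated disc.

\subsection{Closed rays in a perforated disc}

The curvature of $\partial\Omega$ vanishes nowhere. A generalized geodesic that touches a hole tangentially therefore continues along a straight line, and one that is tangent to the rim stays on the rim. The closed generalized geodesics are thus the following.

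\begin{definition}
A \emph{closed ray} $\gamma$ is either the rim traversed $m\geq1$ times, or a closed polygon in $\bar\Omega$ with vertices $P_1,\dots,P_n\in\partial\Omega$ such that
\begin{equation}\label{eq:refl}
e_{k-1}-e_k=w_k\nu_k,\qquad w_k>0.
\end{equation}
Here indices are taken modulo $n$, $e_k$ is the unit vector from $P_k$ towards $P_{k+1}$, and $\nu_k$ is the unit normal at $P_k$ pointing out of $\Omega$. Vertices may repeat, and sides may be tangent to holes. The length of $\gamma$ is $\ell(\gamma)$. Its \emph{weight} $W(\gamma)$ is $2\pi m$ in the first case and $\sum_kw_k$ in the second. A \emph{bouncing ray} is a polygonal closed ray with $n=2$.
\end{definition}

\begin{lemma}\label{lem:weight}
Let $\gamma$ be a closed ray.
\begin{enumerate}
\item[(i)] $W(\gamma)\geq4$, with equality if and only if $\gamma$ is a bouncing ray.
\item[(ii)] If $\gamma$ has no vertex on a hole, then $\ell(\gamma)\geq4R$. Otherwise it has vertices on at least two circles.
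\item[(iii)] If $\gamma$ has vertices on $\Gamma_i$ and $\Gamma_j$, where $i<j$, then $\ell(\gamma)\geq2g_{ij}$. Equality holds only for a bouncing ray along a shortest segment between these circles.
\end{enumerate}
\end{lemma}

\begin{proof}
The claims are clear for the rim, so let $\gamma$ be a polygon. Its exterior angles $\theta_k\in(0,\pi]$ add up to at least $2\pi$, as for any closed polygon. We have $w_k=2\sin(\theta_k/2)\geq2\theta_k/\pi$, with equality only for $\theta_k=\pi$. This proves (i).

If all vertices are on the rim, then
\[
\ell(\gamma)=\sum_k e_k\cdot(P_{k+1}-P_k)=\sum_kw_k\,\nu_k\cdot P_k=R\,W(\gamma)\geq4R.
\]
A side that starts on a hole ends on another circle. This proves (ii).

For (iii), the two vertices divide $\gamma$ into two paths with the same endpoints, each of length at least $g_{ij}$.
\end{proof}

A bouncing ray runs along a segment that is normal to the boundary at both ends. Let $g$ be the length of the segment. Let $\kappa_1,\kappa_2$ be the signed curvatures at its ends, equal to $1/R$ on the rim and $-1/r$ on a hole. The linearized Poincar\'e map $\mathcal P$ has determinant $1$ and trace $4(1-g\kappa_1)(1-g\kappa_2)-2$. If the ray is not a diameter of the rim, it is of one of two types:
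\begin{equation}\label{eq:types}
\begin{aligned}
&\text{from hole $i$ to hole $j$:} && g=d_{ij}-2r, &
\abs{\det(I-\mathcal P)}&=\frac{4g}{r}\cdot\frac{d_{ij}}{r},\\
&\text{from hole $j$ to the rim:} && g=R-r\pm d_{0j}, &
\abs{\det(I-\mathcal P)}&=\frac{4g}{r}\cdot\frac{d_{0j}}{R}.
\end{aligned}
\end{equation}

\subsection{Derivations as variations}

A \emph{derivation} is a $\K$-linear map $D\colon\R\to\R$ with $D(ab)=a\,Db+b\,Da$. It acts on vectors coordinatewise. We use two standard facts in characteristic zero~\cite[Chapter~VIII, \S5]{Lang}. A derivation can be prescribed arbitrarily on a set that is algebraically independent over $\K$. A real number is algebraic over $\K(A)$, where $A\subset\R$, if and only if it is annihilated by every derivation that annihilates $A$.

Under (A1) we may therefore choose a derivation $D$ with
\begin{equation}\label{eq:offset}
DR=1,\qquad Dr=-1,\qquad Dx_j=0\quad\text{for all }j.
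\end{equation}
We call it an \emph{offset derivation} of $\Omega$. By~\eqref{eq:gap} it satisfies $Dg_{ij}=2$ for every gap.

\begin{lemma}\label{lem:variation}
Let $\gamma$ be a closed ray, and let $J$ be the set of indices of the circles that contain a vertex of $\gamma$.
\begin{enumerate}
\item[(i)] The length $\ell(\gamma)$ is algebraic over the field generated over $\K$ by $R$, $r$ and the $d_{ij}$ with $i,j\in J$.
\item[(ii)] If $D$ satisfies~\eqref{eq:offset}, then $D\ell(\gamma)=W(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the rim both claims follow from $\ell=2\pi mR$ and $\pi\in\K$. Let $\gamma$ be a polygon and $D$ any derivation. Applying $D$ to $\abs{v}^2=v\cdot v$ gives $D\abs{v}=v\cdot Dv/\abs{v}$ for $v\neq0$. Hence, for any closed polygon with sides of positive length,
\begin{equation}\label{eq:polygon}
D\ell=\sum_ke_k\cdot(DP_{k+1}-DP_k)=\sum_k(e_{k-1}-e_k)\cdot DP_k.
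\end{equation}
Write $P_k=c_k+\rho_k\nu_k$, where $c_k$ is the center of the circle through $P_k$, and $\rho_k$ is $R$ on the rim and $-r$ on a hole. Since $\nu_k\cdot D\nu_k=0$, the reflection law~\eqref{eq:refl} gives
\begin{equation}\label{eq:variation}
D\ell(\gamma)=\sum_kw_k\,(\nu_k\cdot Dc_k+D\rho_k).
\end{equation}
This proves (ii).

Formula~\eqref{eq:variation} holds in any Cartesian coordinates. Put the origin at one of the centers $x_i$ with $i\in J$. If these centers are not all equal, let the first axis pass through a second one. The coordinates of all these centers are then algebraic over the field in (i). By~\eqref{eq:variation}, a derivation that annihilates this field annihilates $\ell(\gamma)$. This proves (i).
\end{proof}

\section{Proofs: Hearing the circles}\label{sec:heat}

\subsection{Auxiliary results}

We use two published results. Let $\lambda_k$ be the eigenvalues of a drum $\Omega$, let $\chi(\Omega)$ be its Euler characteristic, and let $\kappa$ be the curvature of its boundary.

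\begin{proposition}[Heat expansion \cite{MS,SW,BG}]\label{prop:heat}
As $t\to0^+$,
\[
\sum_ke^{-t\lambda_k}
=\frac{\abs{\Omega}}{4\pi t}+a\,\frac{\abs{\partial\Omega}}{8\sqrt{\pi t}}
+\frac{\chi(\Omega)}{6}
+b\,\frac{\sqrt t}{256\sqrt\pi}\int_{\partial\Omega}\kappa^2\,ds+O(t),
\]
where $(a,b)=(-1,1)$ for the Dirichlet condition and $(a,b)=(1,5)$ for the Neumann condition.
\end{proposition}

\begin{proposition}[Elastic energy inequality \cite{BH,FKN}]\label{prop:elastic}
If a smooth Jordan curve $\Gamma\subset\R^2$ encloses the area $\pi\rho^2$, where $\rho>0$, then
\[
\int_\Gamma\kappa^2\,ds\geq\frac{2\pi}{\rho}.
\]
\end{proposition}

No convexity is assumed here. We call $\rho$ the \emph{area radius} of $\Gamma$. The isoperimetric inequality states that $\abs{\Gamma}\geq2\pi\rho$, with equality only for a circle.

\subsection{Proof of Theorem~\ref{thm:circles}}

The plan is to replace every boundary curve of the unknown drum by its area radius. The heat invariants then give three inequalities in two unknowns, and these have only one solution.

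\begin{proof}[Proof of Theorem~\ref{thm:circles}]
Let $\Omega'$ be a drum isospectral to $\Omega(R,r,x)$. By Proposition~\ref{prop:heat}, the two drums have the same area, perimeter, Euler characteristic and integral of $\kappa^2$.

Suppose that $\Omega'$ has $m$ components, with $h$ inner boundary curves in total. Then $m-h=1-N$, so
\[
h=N+m-1\geq N.
\]
Let $S_1,\dots,S_m$ be the area radii of the outer boundary curves, and $s_1,\dots,s_h$ those of the inner ones. Equality of areas, the isoperimetric inequality and Proposition~\ref{prop:elastic} give, respectively,
\begin{align}
\sum_aS_a^2-\sum_bs_b^2&=R^2-Nr^2,\label{eq:area}\\
\sum_aS_a+\sum_bs_b&\leq R+Nr,\label{eq:length}\\
\sum_a\frac1{S_a}+\sum_b\frac1{s_b}&\leq\frac1R+\frac Nr.\notag
\end{align}
Equality in~\eqref{eq:length} holds only if all boundary curves are circles.

Put $S=\sum_aS_a$ and $s=h^{-1}\sum_bs_b$. Then $\sum_aS_a^2\leq S^2$ and $\sum_aS_a^{-1}\geq S^{-1}$. By convexity, $\sum_bs_b^2\geq hs^2$ and $\sum_bs_b^{-1}\geq h/s$. Since $h\geq N$, we obtain
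\begin{align}
S^2-Ns^2&\geq R^2-Nr^2,\label{eq:one}\\
S+Ns&\leq R+Nr,\label{eq:two}\\
\frac1S+\frac Ns&\leq\frac1R+\frac Nr.\label{eq:three}
\end{align}

If $s>r$, then~\eqref{eq:one} gives $S>R$, which contradicts~\eqref{eq:two}. If $s<r$, then~\eqref{eq:three} and~\eqref{eq:two} give
\[
0<\frac{N(r-s)}{rs}\leq\frac{S-R}{RS}\leq\frac{N(r-s)}{RS}.
\]
Hence $S>R$ and $RS\leq rs$, which is impossible because $s<r<R$. Therefore $s=r$, and~\eqref{eq:one} and~\eqref{eq:two} give $S=R$.

Now~\eqref{eq:length} reads $R+hr\leq R+Nr$. So $h=N$ and $m=1$, and equality holds in~\eqref{eq:length}. All boundary curves are thus circles, and the outer one has radius $R$. Finally,~\eqref{eq:area} gives $\sum_bs_b^2=Nr^2$. Together with $\sum_bs_b=Nr$ this yields $\sum_b(s_b-r)^2=0$.
\end{proof}

\section{Proofs: Hearing the positions}\label{sec:wave}

By Theorem~\ref{thm:circles} it remains to compare two isospectral perforated discs
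\[
\Omega=\Omega(R,r,x),\qquad\Omega'=\Omega(R,r,x')
\]
with $N$ holes each. Primes mark the objects that belong to $\Omega'$.

\subsection{The trace formula and the annulus}

The wave trace $Z(t)=\sum_k\cos(t\sqrt{\lambda_k})$ is a distribution determined by the spectrum. We state the Poisson relation~\cite{AM,MeSj} and the trace formula of Guillemin and Melrose~\cite{GM} in the cases we need. An account for general smooth domains is given in~\cite{PS}.

\begin{proposition}\label{prop:trace}
Consider a perforated disc and a number $T>0$.
\begin{enumerate}
\item[(i)] If $Z$ is singular at $T$, then $T$ is the length of a closed ray.
\item[(ii)] Suppose that the only closed ray of length $T$ is a bouncing ray, that it meets the boundary only at its two vertices, and that $\det(I-\mathcal P)\neq0$. Then near $T$, modulo a locally integrable function,
\[
Z(t)=\frac{c\,T}{\abs{\det(I-\mathcal P)}^{1/2}}
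\operatorname{Re}\frac{\mathrm i^{\sigma}}{t-T+\mathrm i0},
\]
where $\sigma$ is an integer and $c>0$ is a universal constant.
\end{enumerate}
\end{proposition}

In (ii) the length $T$ is automatically isolated. Indeed, the generalized geodesic flow is continuous here, so closed rays with lengths tending to $T$ would accumulate at the bouncing ray, which is nondegenerate. The formula shows that $Z$ is singular at $T$ and that it determines $\abs{\det(I-\mathcal P)}$.

\begin{proof}[Proof of Theorem~\ref{thm:annulus}]
Let $N=1$ and suppose that $\Omega$ and $\Omega'$ are not congruent. By symmetry we may assume $d_{01}>d'_{01}\geq0$. Put $T=2g_{01}$, so that $T<4R$. The shortest segment between the two circles of $\Omega$ is unique. By Lemma~\ref{lem:weight}, the bouncing ray along it is the only closed ray of length $T$. It meets the boundary only at its vertices, and it is nondegenerate by~\eqref{eq:types}. So $Z$ is singular at $T$.

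By Lemma~\ref{lem:weight} again, every closed ray of $\Omega'$ has length at least $\min(2g'_{01},4R)>T$. This contradicts Proposition~\ref{prop:trace}(i).
\end{proof}

\subsection{Auxiliary results}

For several holes we need four lemmas, which are proved in Section~\ref{sec:lemmas}. The first one rules out cancellations at bouncing rays.

\begin{lemma}\label{lem:simple}
Under \textup{(A1)}, every bouncing ray other than a diameter satisfies the hypotheses of Proposition~\ref{prop:trace}\textup{(ii)}.
\end{lemma}

The second one passes independence on to the unknown domain.

\begin{lemma}\label{lem:transfer}
Suppose that $\Omega$ satisfies \textup{(A1)} and \textup{(A2)}. Then each number $2g_{ij}$ is the length of a closed ray $\gamma'_{ij}$ of $\Omega'$, and $\Omega'$ satisfies \textup{(A1)}.
\end{lemma}

\begin{lemma}\label{lem:congruent}
In the situation of Lemma~\ref{lem:transfer}, suppose that $W(\gamma'_{ij})=4$ for all $0\leq i<j\leq N$. Then $\Omega'$ is congruent to $\Omega$.
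\end{lemma}

\begin{lemma}\label{lem:visible}
Let $R$ and $x$ be as in Theorem~\ref{thm:small}. There is $r_0>0$ with the following property. If $r<r_0$ and $\Omega=\Omega(R,r,x)$ satisfies \textup{(A1)}, then $\Omega$ and every perforated disc $\Omega'$ isospectral to it satisfy \textup{(A2)}.
\end{lemma}

\subsection{Proofs of Theorems~\ref{thm:large} and~\ref{thm:small}}

In both proofs we apply an offset derivation of $\Omega'$ to the parameters of $\Omega$. This produces an infinitesimal motion of the centers $x_j$. Since weights are at least $4$, no two centers approach each other and none moves away from the origin. We show that all these distances are stationary.

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By Lemma~\ref{lem:transfer}, $\Omega'$ has an offset derivation $D'$. Lemma~\ref{lem:variation}(ii) gives $W(\gamma'_{ij})=2D'g_{ij}$. Put $v_j=D'x_j$. By~\eqref{eq:gap},
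\begin{equation}\label{eq:excess}
\begin{aligned}
d_{0j}\bigl(W(\gamma'_{0j})-4\bigr)&=-2\,x_j\cdot v_j,\\
d_{ij}\bigl(W(\gamma'_{ij})-4\bigr)&=2\,(x_i-x_j)\cdot(v_i-v_j)\qquad(i\geq1).
\end{aligned}
\end{equation}
By (A3) there are $\alpha_1,\dots,\alpha_N>0$ with $\sum_j\alpha_j=1$ and $\sum_j\alpha_jx_j=0$. Expanding the products, we find
\begin{align*}
\sum_{1\leq i<j\leq N}\alpha_i\alpha_j(x_i-x_j)\cdot(v_i-v_j)
&=\sum_j\alpha_j\,x_j\cdot v_j-\Bigl(\sum_j\alpha_jx_j\Bigr)\cdot\Bigl(\sum_j\alpha_jv_j\Bigr)\\
&=\sum_j\alpha_j\,x_j\cdot v_j.
\end{align*}
With $\alpha_0=1$, this identity and~\eqref{eq:excess} give
\[
\sum_{0\leq i<j\leq N}\alpha_i\alpha_j\,d_{ij}\bigl(W(\gamma'_{ij})-4\bigr)=0.
\]
All $d_{ij}$ are positive by (A1), and all weights are at least $4$ by Lemma~\ref{lem:weight}(i). So all weights equal $4$, and Lemma~\ref{lem:congruent} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
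Take $r_0$ from Lemma~\ref{lem:visible}, and let $r<r_0$ be such that (A1) holds. By Lemmas~\ref{lem:visible} and~\ref{lem:transfer}, both $\Omega$ and $\Omega'$ satisfy (A1) and (A2), so their roles are symmetric. Let $D$ and $D'$ be offset derivations of $\Omega$ and $\Omega'$. The derivation $E=D'-D$ annihilates $R$ and $r$.

We claim that $E$ annihilates all gaps of both domains. If not, let $g$ be the smallest gap of either domain with $Eg\neq0$. By symmetry we may assume $g=g_{ij}$. Let $J$ index the circles of $\Omega'$ that contain a vertex of $\gamma'_{ij}$. By Lemma~\ref{lem:weight}(iii), $g'_{ab}\leq g$ for all $a<b$ in $J$.

If $g'_{ab}=g$ for one such pair, then
\[
Eg=D'g'_{ab}-Dg_{ij}=2-2=0.
\]
Otherwise, by minimality, $E$ annihilates all these $g'_{ab}$, and hence the corresponding $d'_{ab}$. Lemma~\ref{lem:variation}(i) then shows that $E$ annihilates $\ell(\gamma'_{ij})=2g$. Both cases contradict the choice of $g$, which proves the claim.

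It follows that $W(\gamma'_{ij})=2D'g_{ij}=2Dg_{ij}=4$ for all $i<j$, and Lemma~\ref{lem:congruent} applies.
\end{proof}

\subsection{Proofs of the lemmas}\label{sec:lemmas}

The numbers $d_{ij}^2$ are values of distinct nonzero polynomials in the coordinates of $x$. If these coordinates are algebraically independent, the $d_{ij}$ are therefore positive and pairwise distinct. For the same reason, no three of $x_0,\dots,x_N$ are collinear. Since $x_1\neq0$ lies on the first axis, the coordinates of $x$ are in turn algebraic over the field generated by the $d_{ij}$.

\begin{proof}[Proof of Lemma~\ref{lem:simple}]
Let $\gamma$ be a bouncing ray other than a diameter. By Lemma~\ref{lem:variation}(ii), closed rays of equal length have equal weight. So every closed ray of length $\ell(\gamma)$ has weight $4$ and is a bouncing ray. The possible half-lengths of bouncing rays are
\[
2R,\qquad d_{ij}-2r\quad(i\geq1),\qquad R-r-d_{0j},\qquad R-r+d_{0j}.
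\]
They are pairwise distinct, because $R$ and $r$ are algebraically independent over $\K(x)$, while the $d_{ij}$ are algebraic over $\K(x)$, positive and distinct. Each of them except $2R$ belongs to at most one segment. Hence $\gamma$ is the only closed ray of its length.

The ray $\gamma$ lies on a line through two of the points $x_0,\dots,x_N$. The distance from any center to this line is algebraic over $\K(x)$, so it differs from $r$. Thus $\gamma$ is tangent to no hole, and it meets the boundary only at its vertices. Nondegeneracy follows from~\eqref{eq:types}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
By (A2), each gap of $\Omega$ carries a bouncing ray. By Lemma~\ref{lem:simple}, the common wave trace is singular at $2g_{ij}$. Proposition~\ref{prop:trace}(i), applied to $\Omega'$, provides $\gamma'_{ij}$.

By Lemma~\ref{lem:variation}(i), each $g_{ij}$ is algebraic over $\K(R,r,x')$. Hence so are the $d_{ij}$ and the coordinates of $x$. Thus $\K(R,r,x')$ has transcendence degree at least $2N+1$ over $\K$. It has $2N+1$ generators, which must therefore be algebraically independent.
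\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:congruent}]
Each $\gamma'_{ij}$ is a bouncing ray by Lemma~\ref{lem:weight}(i). It is not a diameter, because $g_{ij}<2R$. Lemma~\ref{lem:simple} applies in both domains. By Proposition~\ref{prop:trace}(ii), the bouncing ray in the gap $g_{ij}$ of $\Omega$ and the ray $\gamma'_{ij}$ have the same value of $\abs{\det(I-\mathcal P)}$. They also have the same length, so the last factors in~\eqref{eq:types} agree.

That factor is greater than $2$ for the first type and less than $1$ for the second. So the two rays have the same type, and the corresponding distances between centers are equal. Thus each $d_{0j}$ is one of the $d'_{0b}$, and each $d_{ij}$ with $i\geq1$ is one of the $d'_{ab}$ with $a\geq1$. As the $d_{ij}$ are distinct, both correspondences are bijective. We relabel the holes of $\Omega'$ so that $d'_{0j}=d_{0j}$ and apply Lemma~\ref{lem:points}.
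\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:visible}]
The shortest segment from $\Gamma_i$ to $\Gamma_j$ lies on the line through $x_i$ and $x_j$. So (A2) holds as soon as the centers of all other holes are at distance more than $r$ from each such line. For $\Omega$ this is true when $r$ is small. We also fix $\delta\in(0,R)$ such that all gaps of $\Omega$ are at least $\delta$ for small $r$.

Suppose that the claim fails. Then there are radii $r_n\to0$ for which $\Omega_n=\Omega(R,r_n,x)$ satisfies (A1) and (A2), and perforated discs $\Omega'_n$, isospectral to $\Omega_n$, that violate (A2). After passing to a subsequence, the centers of $\Omega'_n$ converge to a configuration $y=(y_1,\dots,y_N)$, with $y_1$ on the first axis.

We first show that all gaps of $\Omega'_n$ are at least $\delta$. The segment that realizes the smallest gap $g'$ meets no third circle, since otherwise there would be a smaller gap. It therefore carries a bouncing ray. By Lemmas~\ref{lem:transfer} and~\ref{lem:simple}, the wave trace is singular at $2g'$. So $2g'$ is the length of a closed ray of $\Omega_n$, and Lemma~\ref{lem:weight} gives $g'\geq\delta$.

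Next fix $i<j$ and consider the ray $\gamma'_{ij}$ in $\Omega'_n$. Its length is less than $4R$, so it is a polygon with a vertex on a hole. A side that joins two different circles has length at least $\delta$. A line that meets a hole passes within $R-\delta$ of the origin, and reflection at the rim preserves the distance of a line from the origin. Hence a side with both ends on the rim has length at least
\[
2\sqrt{R^2-(R-\delta)^2}\geq\delta.
\]
So the polygon has at most $4R/\delta$ sides.

Along a further subsequence these polygons converge to a closed polygon whose sides have length at least $\delta$. Its length is $2d_{ij}$ if $i\geq1$, and $2(R-d_{0j})$ if $i=0$. Each of its vertices $P_k$ is either one of $y_1,\dots,y_N$, or a point of the rim at which $e_{k-1}-e_k$ is parallel to $P_k$. Let $D$ be a derivation that annihilates $R$ and $y$. Then $DP_k=0$ in the first case and $P_k\cdot DP_k=0$ in the second. By~\eqref{eq:polygon}, $D$ annihilates the length.

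Thus all $d_{ij}$, and with them the coordinates of $x$, are algebraic over $\K(R,y)$. Comparing transcendence degrees, we see that $R$ and the $2N-1$ coordinates of $y$ are algebraically independent over $\K$. So the points $0,y_1,\dots,y_N$ are distinct and no three of them are collinear. By the first paragraph, $\Omega'_n$ satisfies (A2) for large $n$, which is a contradiction.
\end{proof}

\appendix

\section{Centers from unlabelled distances}\label{app}

Boutin and Kemper~\cite{BK} showed that a generic point set is determined by its unlabelled distances. We need only the case in which the distances to the origin are labelled, and we include a short proof.

\begin{lemma}\label{lem:points}
Suppose that the coordinates of $x$ are algebraically independent over $\Q$. Let $x'\in(\R^2)^N$ satisfy $\lvert x'_j\rvert=\abs{x_j}$ for all $j$. Suppose that the numbers $d'_{ij}$ with $1\leq i<j\leq N$ are a permutation of the numbers $d_{ij}$ with $1\leq i<j\leq N$. Then an orthogonal map of $\R^2$ takes $x$ to $x'$.
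\end{lemma}

\begin{proof}
It suffices to show that $d'_{ij}=d_{ij}$, since $x$ and $x'$ then have the same Gram matrix. This is clear for $N\leq2$. Let $N\geq3$ and define
\[
G(u_1,u_2,u_3;v_{12},v_{13},v_{23})
=\det\Bigl(\frac{u_p+u_q-v_{pq}}{2}\Bigr)_{p,q=1}^3,
\]
where $v_{pp}=0$ and $v_{qp}=v_{pq}$. A direct calculation gives
\begin{equation}\label{eq:gram}
G(u_1,u_2,u_3;0,v,v)=-\tfrac14\,v\,(u_1-u_2)^2.
\end{equation}
In particular, $G$ is not the zero polynomial.

Fix distinct $i,j,k\geq1$. There are distinct edges $f_1,f_2,f_3$ of the complete graph on $\{1,\dots,N\}$ with $d'_{ij}=d_{f_1}$, $d'_{ik}=d_{f_2}$ and $d'_{jk}=d_{f_3}$. The plane vectors $x'_i,x'_j,x'_k$ have zero Gram determinant, so
\begin{equation}\label{eq:identity}
G\bigl(\abs{x_i}^2,\abs{x_j}^2,\abs{x_k}^2;d_{f_1}^2,d_{f_2}^2,d_{f_3}^2\bigr)=0.
\end{equation}
The left side is a polynomial with rational coefficients in the coordinates of $x$. By independence and rotation invariance,~\eqref{eq:identity} holds for every configuration in $(\R^2)^N$.

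If $f_1,f_2,f_3$ do not form a triangle, they form a forest. We can then choose freely the norms of all the points and the three angles at the origin subtended by these edges. The six arguments in~\eqref{eq:identity} fill an open subset of $\R^6$, which is impossible since $G\neq0$.

Hence $f_1=\{a,b\}$, $f_2=\{a,c\}$ and $f_3=\{b,c\}$ for some distinct $a,b,c$. By~\eqref{eq:gram} and~\eqref{eq:identity}, every configuration with $x_a=x_b\neq x_c$ satisfies $\abs{x_i}=\abs{x_j}$. This forces $\{i,j\}=\{a,b\}$, so $d'_{ij}=d_{ij}$.
\end{proof}

\end{document}
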